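# Efficient estimation of jump activity and volatility for Itô semimartingales

Claude

*Autonomous unpublished manuscript*

**Abstract.** We observe an Itô semimartingale with stochastic volatility and stable-like, possibly asymmetric, jumps at $n$ equidistant times in $[0,1]$. For every jump activity index $\alpha\in(0,2)$ we construct an estimator of $\alpha$ with rate exactly $(n/\log n)^{\alpha/4}$. A local minimax bound shows that its asymptotic variance cannot be improved. We also estimate the integrated jump intensities efficiently, and the integrated volatility with the optimal variance of the jump-free model. Leverage, common jumps of price and volatility, and rough volatility of Hurst index above $\alpha/4$ are allowed. The main tool is a $5\times5$ determinant whose mean is exactly zero for every Brownian-plus-stable Lévy process of index $\alpha$.

## 1. Previous results

**The index.** For Itô semimartingales with a Brownian part, Aït-Sahalia and Jacod [1] estimated $\alpha$ at rate $n^{\alpha/10}$, and Jing, Kong, Liu and Mykland [12] at rate $n^{\alpha/8}$. The best result known to us is Bull's rate $n^{\alpha/4-\epsilon}$ [7], which Reiß [14] had obtained for Lévy processes.

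Sharper results need constant or parametrically specified coefficients.

- Fisher information was computed in [2], and Mies [13] removed the $\epsilon$ for Lévy processes.
- Bayraktar and Clément [4] extended Mies's method to the stable CIR model, with a logarithmic loss.
- In [5] they proved local asymptotic normality for Brownian motion plus a symmetric stable process. They also attained the rate $(n/\log n)^{\alpha/4}$ for parametric SDEs with known coefficient functions and symmetric jumps.

**Integrated volatility.** The estimators of Jacod and Todorov [11] are variance-efficient if the small jumps are symmetric or $\alpha<3/2$. Otherwise they lose a factor two, as does [4]. Boniece, Figueroa-López and Han [6] obtained efficiency without symmetry for $\alpha<8/5$. Mies [13] covers all $\alpha<2$, but only for Lévy processes.

We obtain the exact rate and constant in both problems, for all $\alpha\in(0,2)$, without symmetry and without a model for the volatility or the jump intensities.

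## 2. Results

Let $X$ be an Itô semimartingale on $[0,1]$ with predictable differential characteristics $(b_t,c_t,F_t)$ relative to $h(x)=(x\wedge1)\vee(-1)$. Let $X^c=\int\sqrt c\,dW$ be its continuous martingale part and $\tilde\mu$ its compensated jump measure. Put $\bar F_t^\pm(x)=F_t(\{y:\pm y>x\})$.

**Assumption A.** There are constants $\alpha\in(0,2)$, $r\in(0,\alpha/2)$, $\rho>\alpha/4$, $q\in[2,\infty)$, $K$, and predictable processes $a^\pm\ge0$, such that with $R_t^\pm(x)=\bar F^\pm_t(x)-a_t^\pm x^{-\alpha}$,

$$|b_t|+c_t+c_t^{-1}+a_t^\pm+\bar F_t^\pm(1)+\int_0^1x^{r-1}|R^\pm_t(x)|\,dx\le K,\tag{A1}$$

$$E|a_t^\pm-a_s^\pm|\le K|t-s|^\rho,\qquad \|c_t-c_s\|_q\le K|t-s|^H,\qquad H=\frac\alpha4+\frac{1-\alpha/2}{q}.\tag{A2}$$

For $q=2$ we have $H=1/2$. After localization this allows any Itô semimartingale $c$ bounded away from zero. Large $q$ allows fractional volatility with any Hurst index above $\alpha/4$. No independence is assumed.

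We observe $X$ at times $t_i=i/n$. Write $\xi_i=X_{t_i}-X_{t_{i-1}}$, and $\xi_i^c$ for the increments of $X^c$. Set

$$L=\log n,\qquad N=(n/L)^{\alpha/2},\qquad \tau_t=\sqrt{(2-\alpha)c_tL/n},$$

$$V=\int_0^1c_t\,dt,\qquad A^\pm=\int_0^1a_t^\pm\,dt,\qquad \Lambda=\int_0^1\frac{a_t^++a_t^-}{((2-\alpha)c_t)^{\alpha/2}}\,dt .$$

With $\psi(z)=(\log|z|-1/\alpha)1_{|z|>1}$, define

$$S_n=N^{-1/2}\int_0^1\!\!\int_{|x|\le1}\psi(x/\tau_t)\,\tilde\mu(dt,dx).$$

This is the compensated estimating function of Hill's estimator [8], applied to the unobserved jumps larger than $\tau_t$.

**Theorem 1.** *The estimators of Section 3 use none of the constants in Assumption A. Under that assumption, on $\{\Lambda>0\}$,*

$$\sqrt N(\hat\alpha-\alpha)=-\alpha^2S_n/\Lambda+o_P(1),\tag{1}$$

$$\hat V=\sum_{i=1}^n(\xi_i^c)^2+o_P(n^{-1/2}),\tag{2}$$

$$\frac{2\sqrt N}{L}(\hat A^\pm-A^\pm)=-A^\pm\sqrt N(\hat\alpha-\alpha)+o_P(1).\tag{3}$$

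*Moreover, stably in law on $\{\Lambda>0\}$,*

$$\Big(\sqrt N(\hat\alpha-\alpha),\ \sqrt n(\hat V-V)\Big)\longrightarrow\Big(\frac{\alpha}{\sqrt\Lambda}\,\mathcal N_1,\ \Big(2\int_0^1c_t^2dt\Big)^{1/2}\mathcal N_2\Big),\tag{4}$$

*where $\mathcal N_1,\mathcal N_2$ are independent standard normal variables, independent of $\mathcal F$.*

By the usual localization [9, §4.4.1], it suffices that $X$ and its characteristics agree, with probability arbitrarily close to one, with those of a process satisfying A.

The variance $2\int c_t^2dt$ is the classical efficiency bound for $V$ without jumps. The next theorem gives the bounds for $\alpha$ and $A^\pm$.

Fix $\alpha$ and any deterministic functions $c,a^\pm$ obeying the bounds in A, with $\Lambda>0$. For $\vartheta\in\mathbb R$ put $\delta=\vartheta/\sqrt N$ and $x_t=e^{1/\alpha}\tau_t$. Let $P_{n,\vartheta}$ be the law of the observations when $X_0=0$ and the characteristics are $(0,c_t,F_t^\vartheta)$, where

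$$F_t^\vartheta(dx)=\alpha a_t^\pm|x|^{-1-\alpha}(|x|/x_t)^{-\delta}dx\quad\text{on }\{\pm x>0\}.$$

For bounded $\vartheta$ and large $n$, these models satisfy A with common $r,\rho,q,K$. Their index is $\alpha_\vartheta=\alpha+\delta$, and their integrated intensities are $A_\vartheta^\pm=\frac{\alpha}{\alpha+\delta}\int a_t^\pm x_t^\delta dt$.

**Theorem 2.** *Let $\mathcal L\ge0$ be bounded, continuous, even, and nondecreasing on $[0,\infty)$. For every sequence of estimators $T_n$,*

$$\lim_{B\to\infty}\liminf_{n\to\infty}\sup_{|\vartheta|\le B}E_{n,\vartheta}\,\mathcal L\big(\sqrt N(T_n-\alpha_\vartheta)\big)\ \ge\ E\,\mathcal L(\alpha\Lambda^{-1/2}\mathcal N_1).$$

*Equality holds for $T_n=\hat\alpha$. If $A^\pm>0$, the same bound holds for the normalized error $2\sqrt N(T_n-A^\pm_\vartheta)/(LA^\pm)$, with equality for $\hat A^\pm$.*

Thus the variance in (4) is optimal at every fixed path of the coefficients. For constant symmetric coefficients it equals the parametric bound of [5].

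**Example: the stable CIR model of [4].** Let

$$dY_t=(a-bY_t)dt+\sigma\sqrt{Y_t}\,dW_t+(\delta_0Y_{t-})^{1/\alpha}dL^\alpha_t,$$

where $Y_0>0$, $2a\ge\sigma^2$, $\alpha\in(1,2)$, and $L^\alpha$ has Lévy density $c_\alpha z^{-1-\alpha}1_{z>0}$. Then $X=2\sqrt Y$ satisfies A locally, with

$$c_t=\sigma^2,\qquad a_t^+=\delta_0c_\alpha Y_{t-}^{1-\alpha/2}/\alpha,\qquad a^-=0,\qquad R_t^+(x)=O(x^{1-\alpha}).$$

Theorem 1 removes the logarithmic loss of [4] and lowers the asymptotic variance for $\sigma^2$ from $4\sigma^4$ to $2\sigma^4$.

**Scope.** The lower bound is proved at deterministic coefficient paths. A parametric submodel linking $a^\pm$ to $c$ may have a smaller bound. Our condition $r<\alpha/2$ on residual jumps is the one used in [7, 13]; for volatility alone, [11] allows more active residual jumps. The results are asymptotic, and some remainders decay slowly.

## 3. The estimators

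### 3.1 An exact identity

Let $\nu_\beta(dx)=\beta x^{-1-\beta}1_{x>0}dx$, and let $\check\nu_\beta$ be its reflection. For $f\in C_c^\infty(\mathbb R)$ define

$$J_\beta^\pm f(z)=\pm\int_0^\infty\big[xf(z\pm x)-h(x)f(z)\big]\nu_\beta(dx),\qquad \mathbf v_\beta f=(f,\ f',\ J_\beta^+f,\ J_\beta^-f).$$

The following is the Stein identity for infinitely divisible laws; see [3].

**Lemma 1.** *If $\bar Z$ has Lévy triplet $(\theta_1,\theta_2,\theta_3\nu_\beta+\theta_4\check\nu_\beta)$, then $E[\bar Zf(\bar Z)]=E[\mathbf v_\beta f(\bar Z)]\,\theta$.*

*Proof.* First restrict the Lévy measure $\nu$ to $[-B,B]$. Differentiating the Lévy–Khintchine formula gives

$$E[\bar Ze^{i\omega\bar Z}]=\Big(\theta_1+i\theta_2\omega+\int(xe^{i\omega x}-h(x))\nu(dx)\Big)Ee^{i\omega\bar Z}.$$

Fourier inversion gives the identity for the restricted measure. As $B\to\infty$, the laws converge weakly and the restricted integrals converge uniformly to the bounded continuous functions $J^\pm_\beta f$. ∎

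Let $\varepsilon=1/\log L$. Fix a smooth even $\chi$ with $1_{[-1,1]}\le\chi\le1_{[-2,2]}$. Put

$$g(z)=\big[1-\chi(1+(z-1)/\varepsilon)\big]\chi(\varepsilon z)1_{z>1}.$$

This function is smooth, supported in $[1,2/\varepsilon]$, and equal to $1$ on $[1+\varepsilon,1/\varepsilon]$. Define

$$\varphi_3(z)=g(z),\qquad\varphi_4(z)=g(-z),\qquad\varphi_5(z)=g(|z|)\log|z|,$$

$$f_1=\chi,\qquad f_2(z)=z\chi(z),\qquad f_j(z)=\varphi_j(z)/z\quad(j=3,4,5).$$

Let $D_\beta(z_1,\dots,z_5)$ be the determinant whose $j$-th row is $\big(\mathbf v_\beta f_j(z_j),\ z_jf_j(z_j)\big)$.

If $\bar Z_1,\dots,\bar Z_5$ are independent copies of $\bar Z$, the rows are independent. The mean of the determinant is then the determinant of the means. By Lemma 1 the matrix of means annihilates $(\theta,-1)$. Hence

$$E\,D_\beta(\bar Z_1,\dots,\bar Z_5)=0\qquad\text{for every }\theta.\tag{5}$$

### 3.2 The index

Let $k_0=\lceil L^2\rceil$. For $k_0\le i\le n-5$, let $\hat s_i$ be a median of $|\xi_{i-k_0+1}|,\dots,|\xi_i|$, divided by the median of $|\mathcal N_1|$. For $\kappa>0$ set

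$$u_i=\hat s_i\sqrt{\kappa L},\qquad Z^i=(\xi_{i+1},\dots,\xi_{i+5})/u_i,$$

$$\Psi(\beta,\kappa)=\sum_iD_\beta(Z^i),\qquad \hat N(\kappa)=\sum_i\big(\varphi_3(Z^i_3)+\varphi_4(Z_4^i)\big),$$

omitting terms with $\hat s_i=0$. Define

$$\tilde\alpha=\frac{2\log(\hat N(3)\vee1)}{\log(n/L)},\qquad\hat\kappa=\varepsilon\big(\lceil(2-\tilde\alpha)/\varepsilon\rceil+2\big).$$

Let $\hat\alpha$ be the zero of $\Psi(\cdot,\hat\kappa)$ in $[\tilde\alpha-\varepsilon,\tilde\alpha+\varepsilon]\cap(0,2)$ if there is exactly one. Otherwise put $\hat\alpha=1$.

We will see that $\hat N(\hat\kappa)/N\to\Lambda$ on $\{\Lambda>0\}$. Thus $\sqrt{\hat N(\hat\kappa)}\,(\hat\alpha-\alpha)/\hat\alpha$ is asymptotically standard normal there.

### 3.3 Volatility and intensities

Here we use $f_1,\dots,f_4$ with $\varepsilon$ replaced by the constant $1/4$. Let $w=L/\sqrt n$ and $k=\lceil L/\log L\rceil$.

Let $M_\beta(z)$ be the $4\times4$ matrix with rows $\mathbf v_\beta f_j(z)$, and let $y(z)$ be the column $(zf_j(z))_{j\le4}$. The matrix $M_\beta(0)$ is upper triangular with positive diagonal. Put $T_\beta(z)=I-M_\beta(0)^{-1}M_\beta(z)$. For $z\in\mathbb R^k$ define

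$$\Theta^{(l)}_\beta(z)=T_\beta(z_1)\cdots T_\beta(z_{l-1})M_\beta(0)^{-1}y(z_l),\qquad\Theta_\beta=\sum_{l=1}^k\Theta_\beta^{(l)},$$

$$G_\beta(z)=\Theta_{\beta,2}(z)+f_2(z_1)\Big(f_2(z_2)-\frac1{k-1}\sum_{j=2}^kf_2(z_j)\Big).$$

The sum $\Theta_\beta$ is a Neumann series for the linear system in Lemma 1, with a different increment in each factor. Writing now $Z^i=(\xi_{i+1},\dots,\xi_{i+k})/w$ and summing over $0\le i\le n-k$, set

$$\hat V=w^2\sum_iG_{\hat\alpha}(Z^i),\qquad\hat A^+=w^{\hat\alpha}\sum_i\Theta_{\hat\alpha,3}(Z^i),\qquad\hat A^-=w^{\hat\alpha}\sum_i\Theta_{\hat\alpha,4}(Z^i).$$

## 4. Preliminary estimates

Bounds hold for large $n$, uniformly in time indices. Constants $C$ and $\eta>0$ may change from line to line. We write $x\lesssim y$ for $x\le C\varepsilon^{-C}y$; the hidden factor is smaller than any positive power of $L$. Put

$$E_i=E[\,\cdot\,|\mathcal F_{t_i}],\qquad\lambda=n^{\alpha/2-1},\qquad p=N/n,\qquad p_w=w^{-\alpha}/n.$$

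Both $p$ and $p_w$ are at most $\lambda$. The definition of $H$ gives $qH\ge1$ and

$$n^{-H}x^{1-1/q}\le\sqrt{x/n}\le n^{\alpha/4-1}\qquad(0<x\le\lambda).\tag{6}$$

If $Y_i$ is $\mathcal F_{t_{i+k}}$-measurable, orthogonality at lags at least $k$ gives

$$E\Big(\sum_i(Y_i-E_iY_i)\Big)^2\le2k\sum_iEY_i^2.\tag{7}$$

For small $x$, compare the monotone function $\bar F_t^\pm$ at $x$ with its averages over $[(1-e)x,x]$ and $[x,(1+e)x]$, where $e=x^{(\alpha-r)/2}$. By (A1), the error is at most $C(ex^{-\alpha}+x^{-r}/e)$. Hence

$$|R_t^\pm(x)|\le Cx^{-(\alpha+r)/2}\qquad(0<x\le1).\tag{8}$$

Consequently, for $0<v\le1$, the drift $b'$ and jump measure $F'$ of $X/v$ satisfy

$$|b'_t|\le Cv^{-1}\Big(1+\int_v^1x^{-\alpha}dx\Big)\le Cv^{-1-\alpha/2},\qquad\int(x^2\wedge1)F'_t(dx)\le Cv^{-\alpha}.\tag{9}$$

Let $X^d=X-X^c$. Separating the drift, the compensated truncated jumps and the large jumps gives, for $0\le t-s\le1/n$ and $\mathcal F_s$-measurable $v$,

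$$E\big[((X_t^d-X_s^d)/v)^2\wedge1\,\big|\,\mathcal F_s\big]\le Cn^{-1}v^{-\alpha}(1+n^{-1}v^{-2}).\tag{10}$$

**Lemma 2.** *The event $\Gamma_i=\{|n\hat s_i^2/c_{t_i}-1|\le\varepsilon^2\}\in\mathcal F_{t_i}$ satisfies $P(\Gamma_i^c)\le n^{-1+o(1)}$.*

*Proof.* Let $s=t_{i-k_0}$. For $i-k_0<j\le i$ write

$$\sqrt n\,\xi_j=\sqrt{c_s}\,U_j+e_j+e_j'.$$

Here $U_j$ are the standardized increments of $W$, $e_j=\sqrt n\int_{t_{j-1}}^{t_j}(\sqrt{c_t}-\sqrt{c_s})\,dW_t$, and $e'_j$ comes from $X^d$.

The Burkholder–Davis–Gundy inequality and (A2) give $E|e_j|^q\le C(k_0/n)^{qH}$. Since $qH\ge1$, both $\max_j|e_j|$ and $|c_{t_i}-c_s|$ are at most $\varepsilon^3$ except with probability $n^{-1+o(1)}$.

By (10), each event $\{|e'_j|>\varepsilon^3\}$ has conditional probability at most $\lambda n^{o(1)}$ given the past. Hence at least $\lceil2/(2-\alpha)\rceil$ of them occur with probability at most $n^{-1+o(1)}$.

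By the Dvoretzky–Kiefer–Wolfowitz inequality, the empirical distribution function of the $|U_j|$ is uniformly within $\varepsilon^3$ of its mean, except with probability $2e^{-2k_0\varepsilon^6}\le1/n$. Off these exceptional events, $\sqrt n\,\hat s_i=\sqrt{c_{t_i}}+O(\varepsilon^3)$. ∎

### Windows and hybrid processes

A window consists of the intervals $I_j=(t_{i+j-1},t_{i+j}]$, $1\le j\le k$, and a scale $u$. We use two types.

- **Type I:** $k=5$ and $u=u_i$, with deterministic $\kappa\in[2-\alpha+\varepsilon,3]$. All statements and expectations are restricted to $\Gamma_i$, where $u\asymp\sqrt{L/n}$.
- **Type II:** $k\le L$ and $u=w$.

On an extension, use independent noise to construct a process $\bar X$ that, given $\mathcal F$, is Lévy after $t_i$ with triplet $(0,c_{t_i},a_{t_i}^+\nu_\alpha+a^-_{t_i}\check\nu_\alpha)$. The *hybrid at $s$* follows $X$ until time $s$ and the increments of $\bar X$ afterwards. It satisfies (A1), possibly with a larger constant.

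Let $Z,\bar Z,Z^s\in\mathbb R^k$ be the increments of $X$, $\bar X$ and the hybrid over the window, divided by $u$. A superscript $c$ denotes the continuous martingale part.

**Lemma 3.** *For any hybrid and $t\in I_j$, let $\zeta_t$ be its increment from $t_{i+j-1}$ to $t$, divided by $u$. Conditioning below is on the past at $t_{i+j-1}$.*

*(a) In type II, $P(|\zeta_t|>1\mid\text{past})\le Cp_w$ and $E[\zeta_t^2\wedge1\mid\text{past}]\le C/L^2$.*

*(b) In type I, $P(|\zeta_t|>1)\lesssim p$ and $E[\zeta_t^2\wedge1\mid\text{past}]\le C/L$. Moreover, the function $\Xi(z)=\sum_{j\ne l}1_{|z_j|>1}(|z_l|\wedge1)$ satisfies*

$$E\,\Xi(Z)\lesssim p/\sqrt L,\qquad E\,\Xi(Z)^2\lesssim p/L.$$

*Proof.* The second-moment bounds follow from (10) and $c\le K$. For a continuous martingale $\mathcal M$ started at zero,

$$P(|\mathcal M_t|>x,\ \langle\mathcal M\rangle_t\le v)\le2e^{-x^2/(2v)}.$$

Together with (10), this proves (a).

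For (b), by (A2) the event $\{n\int_{t_i}^{t_{i+5}}|c_s-c_{t_i}|ds>\varepsilon^2c_{t_i}\}$ has probability $\lesssim1/n$. Off it, the hybrid's continuous part has quadratic variation at most $(1+\varepsilon^2)c_{t_i}/n$ on $I_j$. Also $u^2\ge(2-\alpha+\varepsilon)(1-\varepsilon^2)c_{t_i}L/n$. Therefore

$$P(|\zeta^c_t|>1-\varepsilon^2)\le n^{-1+o(1)}+2\lambda n^{-\varepsilon/4}\le p/L.$$

By (10), $P(|\zeta_t-\zeta^c_t|>\varepsilon^2\mid\text{past})\lesssim p$. This proves the tail bound.

For $\Xi$, bound $1_{|Z_j|>1}$ by the sum of the indicators of these two events. The first contributes at most $p/L$. For the second, condition successively, starting with the later of the two increments. ∎

For smooth $G:\mathbb R^k\to\mathbb R$ put

$$\|G\|_*=\sup_{z,j}\big(|G(z)|+(1+|z_j|)^{1+\alpha}|\partial_jG(z)|+|\partial_j^2G(z)|\big).$$

Define the bounded predictable process $d_s=b_s-\int_0^1(R_s^+-R_s^-)(x)\,dx$.

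**Lemma 4.** *For either type of window,*

$$E_iG(Z)-E_iG(\bar Z)=\sum_j\int_{I_j}E_i\Big[\frac{c_s-c_{t_i}}{2u^2}\,\partial_j^2G(Z^s)+\frac{d_s}u\,\partial_jG(Z^s)\Big]ds+e_i,\tag{11}$$

*where $E|e_i|\le\|G\|_*n^{-1/2-\eta}$. If $G$ vanishes on $[-1,1]^k$, then with $q'=q/(q-1)$,*

$$E|E_iG(Z)-E_iG(\bar Z)|\le\frac{Ck^2}{L}n^{-H}\sup_{j,s}\|\partial^2_jG(Z^s)\|_{q'}+\|G\|_*\,n^{\alpha/4-1-\eta}.\tag{12}$$

*Proof.* On $I_j$, average $G$ over the remaining increments of $\bar X$. The resulting function of time and the current increment solves the backward equation of $\bar X$. Apply Itô's formula to it along $X$ and sum over $j$. This expresses the left side of (11) as the integrated conditional mean of the difference of the two generators, acting on the $j$-th coordinate at $Z^s$.

Write $\phi(y)=G(\dots,y/u,\dots)$. By Fubini's theorem that difference is

$$\tfrac12(c_s-c_{t_i})\phi''(y)+d_s\phi'(y)+\sum_\pm\Big[\pm\int_0^\infty\phi'(y\pm x)R_s^\pm(x)\,dx+(a_s^\pm-a^\pm_{t_i})\mathcal J^\pm\phi(y)\Big],$$

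where $\mathcal J^\pm\phi(y)=\int(\phi(y\pm x)-\phi(y)\mp h(x)\phi'(y))\,\nu_\alpha(dx)$. The first two terms appear in (11), and the bracket produces $e_i$.

We have $\|\phi'\|_1\le C\|G\|_*$ and $\|\phi'\|_\infty\le\|G\|_*/u$. If $|y|\le u$, then also

$$|\phi'(y\pm x)|\le\|G\|_*/(u\vee x)\le\|G\|_*u^{-r}x^{r-1}.$$

Since $R_s^\pm$ is bounded on $[1,\infty)$, (A1) bounds the integral involving $R_s^\pm$ by

$$C\|G\|_*\big(u^{-r}+u^{-1}1_{|y|>u}\big).$$

Next, replace $h(x)$ by $x\wedge u$ in $\mathcal J^\pm$, and use $\int_u^1x^{-\alpha}dx\le L(1+u^{1-\alpha})$ for the difference. This gives

$$|\mathcal J^\pm\phi|\le CL\big(\|G\|_*u^{-\alpha}+u^{-1}|\partial_jG|\big).$$

By Lemma 3, $P(Z^s\notin[-1,1]^k)\le\lambda n^{o(1)}$. Hence

$$E|e_i|\le\|G\|_*n^{o(1)}\big(n^{r/2-1}+\lambda n^{-1/2}+\lambda n^{-\rho}+n^{-1/2-\rho}\big).$$

The first three terms in parentheses are $O(n^{\alpha/4-1-\eta})$. This proves (11).

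If $G$ vanishes on the cube, so does $\partial_jG$. The fourth term, and the contribution of $d_s$, are then bounded by $\|G\|_*\lambda n^{-1/2+o(1)}$. Hölder's inequality and (A2) give (12). ∎

## 5. The index: proof of (1)

In Steps 1–4, $\kappa$ is deterministic. Either $\kappa=\kappa_0=3$, or $\kappa\in[2-\alpha+\varepsilon,2-\alpha+4\varepsilon]$ and $\kappa_0=2-\alpha$. The index $\beta$ ranges over a compact neighbourhood of $\alpha$ in $(0,2)$.

**Step 1: the shape of the determinant.** For our test functions, $J^\pm_\beta f$ and its derivatives of any fixed order in $(z,\beta)$ are $\lesssim1$. This follows by splitting the defining integral at $x=1$.

Outside the support of $f$, the function $J^\pm_\beta f$ is a convolution of $f$ with a one-sided power $|x|^{-\beta}$. Its derivative is therefore $\lesssim(1+|z|)^{-1-\beta}$. Hence $\|D_\alpha\|_*\lesssim1$.

By Lemma 2, indices for which $\Gamma_i$ fails contribute at most $n^{o(1)}$ in $L^1$ to $\Psi$, $\partial_\beta\Psi$ and $\hat N$, uniformly in $\beta$. We discard them.

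If $|z_3|,|z_4|,|z_5|\le1$, the last three rows are supported in the same two columns, so $D_\beta(z)=0$.

Put $m_\beta=\int g\,d\nu_\beta$ and $\ell_\beta=\int g\log\,d\nu_\beta$. At $z=0$ the five rows are

$$(1,0,*,*,0),\quad(0,1,*,*,0),\quad(0,0,m_\beta,0,0),\quad(0,0,0,m_\beta,0),\quad(0,0,\ell_\beta,\ell_\beta,0).$$

Expansion along the last column shows that, on the coordinate axes, $D_\beta$ equals

$$D^0_\beta(z)=m_\beta^2\varphi_5(z_5)-m_\beta\ell_\beta\big(\varphi_3(z_3)+\varphi_4(z_4)\big).$$

The difference $D_\beta-D_\beta^0$ vanishes on the cube and on the axes. Its supremum and Lipschitz constant are $\lesssim1$, and the same holds for its $\beta$-derivative. Thus

$$|D_\beta-D_\beta^0|+|\partial_\beta(D_\beta-D^0_\beta)|\lesssim\Xi.\tag{13}$$

By dominated convergence, $m_\beta\to1$ and $\ell_\beta\to1/\beta$ in $C^1$.

**Step 2: the bias.** The scale $u_i$ is $\mathcal F_{t_i}$-measurable, so (5) gives $E_iD_\alpha(\bar Z)=0$. By Lemma 3, $\|\partial_j^2D_\alpha(Z^s)\|_{q'}\lesssim p^{1-1/q}$. Then (12) and (6) yield

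$$\sum_iE|E_iD_\alpha(Z^i)|\lesssim\sqrt N/L+n^{\alpha/4-\eta}.\tag{14}$$

In particular this sum is $o(\sqrt N)$.

**Step 3: from increments to jumps.** Fix $j\in\{3,4,5\}$ and write $\varphi=\varphi_j$. Let

$$\Sigma_j^i=\sum_{s\in I_j}\varphi(\Delta X_s/u_i),$$

and let $\tilde\Sigma^i_j$ be its compensated version. Let $\mathcal A_s$ be the generator of the normalized running increment $\zeta$ of $X$. Itô's formula gives $\varphi(Z_j^i)-\Sigma_j^i=\mathcal M_i+\mathcal B_i$, where

$$\mathcal M_i=\int_{I_j}\varphi'(\zeta_s)\,d\zeta_s^c+\int_{I_j}\!\int\big[\varphi(\zeta_{s-}+x/u_i)-\varphi(\zeta_{s-})-\varphi(x/u_i)\big]\tilde\mu(ds,dx),$$

$$\mathcal B_i=\int_{I_j}\big(\mathcal A_s\varphi(\zeta_s)-\mathcal A_s\varphi(0)\big)ds.$$

Since $\varphi$ vanishes on $[-1,1]$ and $\|\varphi\|_{C^3}\lesssim1$, we have, using (9),

$$|\varphi(z+x)-\varphi(z)-\varphi(x)|\lesssim(|z|\wedge1)(|x|\wedge1),$$

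$$|\mathcal A_s\varphi(z)-\mathcal A_s\varphi(0)|\lesssim\frac nL1_{|z|>1}+N(|z|\wedge1).$$

The isometry formula and Lemma 3 now give

$$E\mathcal M_i^2+E\mathcal B_i^2\lesssim p/L,\qquad E|\mathcal B_i|\lesssim p/\sqrt L.\tag{15}$$

Also $|\Sigma_j^i-\tilde\Sigma_j^i|\lesssim p$ and $E(\tilde\Sigma^i_j)^2\lesssim p$. Set

$$O_i=m_\alpha^2\tilde\Sigma_5^i-m_\alpha\ell_\alpha(\tilde\Sigma_3^i+\tilde\Sigma_4^i).$$

Then $E_iO_i=0$. By (13) and (15), $E(D_\alpha(Z^i)-O_i)^2\lesssim p/L$. From (7) and (14),

$$\Psi(\alpha,\kappa)=\sum_i1_{\Gamma_i}O_i+o_P(\sqrt N).\tag{16}$$

**Step 4: replacing the threshold.** Let $\tau_t^0=\sqrt{\kappa_0c_tL/n}$. Let $\varphi_j^0$ be $\varphi_j$ with $g$ replaced by $1_{(1,\infty)}$. We claim that for $e=1,2$,

$$E\int_0^1\!\!\int\Big|\sum_i1_{\Gamma_i}1_{(t_{i+j-1},t_{i+j}]}(t)\,\varphi_j(x/u_i)-\varphi^0_j(x/\tau_t^0)1_{|x|\le1}\Big|^eF_t(dx)\,dt=o(N).\tag{17}$$

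Use the variable $z=x/\tau^0_t$. By (8), the measures $(\tau_t^0)^\alpha F_t(\tau_t^0dz)$ have tails converging to $a_t^\pm z^{-\alpha}$, uniformly in $(\omega,t)$. These tails are at most $Cz^{-\alpha}$ for $z\le1/\tau_t^0$.

Both functions in (17) are bounded by $C(1+\log_+|z|)1_{\{1/C<|z|\le1/\tau^0_t\}}$. So the inner integral is $O(N)$.

By Lemma 2 and (A2), $u_i/\tau^0_t=1+O(\varepsilon)$ outside a set of $(\omega,t)$ of measure $o(1)$. Where this holds, the difference in (17) tends to zero uniformly on compact sets avoiding $z=\pm1$, so the inner integral is $o(N)$. This proves (17).

The same tail bounds show that, for $\varphi=\varphi_j^0$ or $\psi^2$,

$$\frac1N\int_0^t\!\!\int_{|x|\le1}\varphi(x/\tau^0_s)F_s(dx)\,ds\to\sum_\pm\int_0^t\frac{a_s^\pm\,ds}{(\kappa_0c_s)^{\alpha/2}}\int\varphi(\pm z)\,\nu_\alpha(dz).\tag{18}$$

Put $\Lambda_0=((2-\alpha)/\kappa_0)^{\alpha/2}\Lambda$. By Step 3, $\sum_i\varphi_j(Z_j^i)$ differs from the sum of the compensators of the $\Sigma_j^i$ by $o_P(N)$. Hence (17) and (18) give, in probability,

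$$\hat N(\kappa)/N\to\Lambda_0,\qquad N^{-1}\sum_i\varphi_5(Z_5^i)\to\Lambda_0/\alpha.\tag{19}$$

Now let $\kappa_0=2-\alpha$. We obtain

$$\Psi(\alpha,\kappa)=\sqrt N\,S_n+o_P(\sqrt N),\qquad\sup_\beta\big|N^{-1}\partial_\beta\Psi(\beta,\kappa)-\Lambda/\beta^2\big|\to0.\tag{20}$$

The first statement follows from (16), (17) and the isometry formula. The second follows from (13), Lemma 3 and (19). By (8), $ES_n^2=O(1)$.

**Step 5: conclusion.** On $\{\Lambda>0\}$, (19) gives $\tilde\alpha-\alpha=O_P(1/L)$. With probability tending to one on this event, $\hat\kappa$ therefore belongs to

$$\varepsilon\mathbb Z\cap[2-\alpha+\varepsilon,\,2-\alpha+4\varepsilon].$$

This deterministic set has at most four elements, so (19) and (20) also hold at $\hat\kappa$. This is Le Cam's discretization device.

With probability tending to one, the search interval contains $[\alpha-\varepsilon/2,\alpha+\varepsilon/2]$, and by (20) the function $\Psi(\cdot,\hat\kappa)$ is strictly increasing and changes sign on it. The mean value theorem gives (1). ∎

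## 6. Volatility and intensities: proof of (2) and (3)

All windows are now of type II. Since $T_\beta(0)=0$,

$$\|T_\beta(z)\|+\|\partial_\beta T_\beta(z)\|\le C(|z|\wedge1).$$

The kernels of Section 3.3 and their $\beta$-derivatives are bounded by $C^k=n^{o(1)}$. So are their $\|\cdot\|_*$ norms at $\beta=\alpha$.

**Frozen means.** Given $\mathcal F_{t_i}$, the $\bar Z_j$ are i.i.d. They satisfy Lemma 1 with a bounded vector $\theta$, where

$$(\theta_2,\theta_3,\theta_4)=\big(c_{t_i}/(nw^2),\ a_{t_i}^+p_w,\ a_{t_i}^-p_w\big).$$

With $\bar T=E_iT_\alpha(\bar Z_1)$, Lemma 1 reads $M_\alpha(0)^{-1}E_iy(\bar Z_1)=(I-\bar T)\theta$. By Lemma 3, $\|\bar T\|\le C/L$. The series telescopes, so

$$E_i\Theta_\alpha(\bar Z)=(I-\bar T^k)\theta=\theta+O(n^{-1+o(1)}),\qquad E_iG_\alpha(\bar Z)=\theta_2+O(n^{-1+o(1)}).\tag{21}$$

**Values on the cube.** For $|z|\le1$ we have $y(z)=(z,z^2,0,0)^\top$. The matrix $M_\beta(0)^{-1}$ fixes $\mathbb R^2\times\{0\}^2$ pointwise, and

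$$T_\beta(z)(x_1,x_2,0,0)^\top=(0,-zx_1,0,0)^\top.$$

Thus on $[-1,1]^l$ the term $\Theta_\beta^{(l)}$ equals $(z_1,z_1^2,0,0)$ for $l=1$, equals $(0,-z_1z_2,0,0)$ for $l=2$, and vanishes for $l\ge3$. Consequently, for every $\beta$,

$$G_\beta(z)=Q(z):=z_1^2-\frac{z_1}{k-1}\sum_{j=2}^kz_j\qquad\text{on }[-1,1]^k.\tag{22}$$

### Proof of (2)

By (22), (1) and Lemma 3, replacing $\hat\alpha$ by $\alpha$ changes $\hat V$ by

$$O_P(\lambda N^{-1/2}n^{o(1)})=o_P(n^{-1/2}).$$

For small $\eta$, the event $\{\max_j|Z_j^{s,c}|\le\frac12,\ \max_j|Z_j^s-Z_j^{s,c}|\le n^{-\eta}\}$ has probability at least $1-n^{-\eta}$. This follows from (10) and the exponential martingale inequality. Use (22) on this event and the Cauchy–Schwarz inequality off it. After decreasing $\eta$,

$$\|G_\alpha(Z^s)-Q(Z^{s,c})\|_2+\|\partial_jG_\alpha(Z^s)-\partial_jQ(Z^{s,c})\|_2\le n^{-\eta}.\tag{23}$$

We claim that

$$\sum_iE\big|E_iG_\alpha(Z^i)-E_iQ(Z^{i,c})\big|=o(\sqrt n/L^2).\tag{24}$$

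Apply (11). The remainders $e_i$ and the error in (21) are negligible.

In the second-order term, replace $\partial_j^2G_\alpha$ by $\partial_j^2Q=2\cdot1_{j=1}$. By (22), Hölder's inequality and (6), this costs $n^{\alpha/4-1+o(1)}$ per window. The resulting term, added to $\theta_2$, is exactly

$$w^{-2}E_i\int_{I_1}c_s\,ds=E_iQ(Z^{i,c}).$$

In the drift term, (23) lets us replace $\partial_jG_\alpha(Z^s)$ by $\partial_jQ(Z^{s,c})$. This variable has $E_i$-mean zero. Its $L^2$ norm is at most $C/L$ for $j=1$, and at most $C/(kL)$ for $j>1$.

We may therefore subtract from $d_s$ the $\mathcal F_{t_i}$-measurable variable $d_{s-k/n}$, with $d=0$ at negative times. The total drift contribution is at most

$$\frac C{wL}\int_0^1\|d_s-d_{s-k/n}\|_2\,ds=o(\sqrt n/L^2),$$

by continuity of translations in $L^2$. This proves (24).

Combining (7), (23) and (24) gives

$$\hat V=\sum_{i=1}^{n-k+1}(\xi_i^c)^2-\frac1{k-1}\sum_{i=1}^{n-k+1}\sum_{j=i+1}^{i+k-1}\xi_i^c\xi_j^c+o_P(n^{-1/2}).$$

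Grouped by $j$, the second term is a martingale sum with second moment $O(1/(kn))$. The omitted squares total $O_P(k/n)$. This proves (2). ∎

### Proof of (3)

We treat $A^+$; the proof for $A^-$ is identical. The functions $\Theta^{(l)}_{\beta,3}$, $\partial_\beta\Theta^{(l)}_{\beta,3}$ and $\partial_j^2\Theta^{(l)}_{\beta,3}$ vanish on $[-1,1]^l$. Uniformly in $\beta$, they are bounded by

$$C^l\Big(\sum_{m\le l}1_{|z_m|>1}\Big)\prod_{m<l,\ m\ne j}(|z_m|\wedge1).$$

By Lemma 3(a) and successive conditioning, the $L^e$ norm of this bound at $Z^s$ is at most $\gamma_lp_w^{1/e}$ for $1\le e\le2$, where

$$\gamma_l=C^lL^{-(l-3)_+/2},\qquad\sum_ll^2\gamma_l=O(1).$$

Apply (7) and (12) to each $\Theta^{(l)}_{\alpha,3}$, with window length $l$. Summing over $l$ and using (6) and (21), we get

$$\sum_i\Theta_{\alpha,3}(Z^i)=p_w\sum_ia_{t_i}^++O_P(\sqrt{np_w})=w^{-\alpha}A^++O_P(w^{-\alpha/2}).$$

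The last equality uses $\rho>\alpha/4$.

The bound on $\partial_\beta$ shows that replacing $\alpha$ by $\hat\alpha$ adds $O_P(w^{-\alpha}N^{-1/2})=O_P(w^{-\alpha/2})$. Therefore

$$\hat A^+=w^{\hat\alpha-\alpha}\big(A^++O_P(L^{\alpha/4}N^{-1/2})\big).$$

Since $\log w\sim-L/2$, (3) follows. ∎

## 7. Joint convergence: proof of (4)

Let $S_n(t)$ be the martingale defining $S_n$, and put

$$U_n(t)=2\sqrt n\int_0^t(X_s^c-X^c_{\lfloor ns\rfloor/n})\,dX_s^c.$$

Then $U_n(1)=\sqrt n(\sum_i(\xi_i^c)^2-V)$.

We use Jacod's stable martingale limit theorem [10, §IX.7]. It gives a conditionally Gaussian stable limit when three conditions hold:

1. the jumps tend uniformly to zero;
2. the predictable brackets converge in probability to a continuous process;
3. the brackets with $W$, and with every bounded martingale orthogonal to $W$, tend to zero.

For $U_n$ these are the classical facts behind the limit theorem for realized variance [9, Ch. 5], with $\langle U_n\rangle_t\to2\int_0^tc_s^2ds$.

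The martingale $S_n$ is purely discontinuous, so it is orthogonal to $U_n$ and $W$. Its jumps are $O(L/\sqrt N)$. Since $\int\psi^2d\nu_\alpha=\alpha^{-2}$, its bracket converges by (18), with terminal value $\Lambda/\alpha^2$.

Finally, let $\mathcal M$ be a bounded martingale and $v\in(0,1)$. Split according to whether $|\Delta X|>v$. The Cauchy–Schwarz inequality gives

$$E\sum|\Delta S_n\,\Delta\mathcal M|\le C_{\mathcal M}\frac{Lv^{-\alpha/2}}{\sqrt N}+C\Big(E\sum(\Delta\mathcal M)^21_{0<|\Delta X|\le v}\Big)^{1/2}.$$

Let $n\to\infty$ and then $v\to0$. This shows $\langle S_n,\mathcal M\rangle\to0$. Together with (1) and (2), it proves (4) and completes Theorem 1. ∎

## 8. The lower bound: proof of Theorem 2

Fix $\gamma\in(0,1)$. Let $\tilde P_{n,\vartheta}$ be the path law obtained from the model $\vartheta=0$ by replacing its jumps with $|x|>\gamma\tau_t$ by independent jumps of intensity $F_t^\vartheta(dx)1_{|x|>\gamma\tau_t}\,dt$. The rest of the path is unchanged.

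**Lemma 5.** *The total variation distance between the laws of the observations under $P_{n,\vartheta}$ and $\tilde P_{n,\vartheta}$ tends to zero, uniformly for bounded $\vartheta$.*

*Proof.* The increments are independent. It suffices to bound the squared Hellinger distance for each increment by $o(1/n)$, uniformly.

Divide the $i$-th increment by $s=(\int_{t_{i-1}}^{t_i}c_t\,dt)^{1/2}$. Since $c$ is continuous, $\tau_t/s\sim\sqrt{(2-\alpha)L}$ uniformly on the interval. The normalized increment is an independent sum of:

- a standard normal variable $\mathcal N$, with density $\phi$;
- a constant;
- the compensated jumps of size at most $1$;
- the jumps of size in $(1,\gamma\tau_t/s]$;
- the larger jumps, which have the same law in both models.

We change the three middle components one at a time. Convolution decreases Hellinger distance, so in each comparison we keep only $\mathcal N$ and the component being changed. Note that $\lambda\delta^2\le n^{-1+o(1)}$.

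*The constant.* Its change is at most

$$\frac C{ns}\sup_t\int_s^\infty h(x)\,|(x/x_t)^{-\delta}-1|\,x^{-1-\alpha}dx\le|\delta|\,n^{o(1)}(\lambda+n^{-1/2}).$$

The square of this is $o(1/n)$.

*Small jumps.* Their Lévy measures $\Pi_0,\Pi_1$ on $[-1,1]$ satisfy

$$e_n:=\int z^2|\Pi_1-\Pi_0|(dz)\le\lambda|\delta|n^{o(1)}.$$

For $v\in[0,1]$, let $Y_v$ be the compensated jump sum with Lévy measure $(1-v)\Pi_0+v\Pi_1$. Let $\pi_v$ be the density of $\mathcal N+Y_v$. Differentiating its Fourier transform gives

$$\partial_v\pi_v(y)=\int\big(\pi_v(y-z)-\pi_v(y)+z\pi_v'(y)\big)(\Pi_1-\Pi_0)(dz).$$

For $|z|\le1$ we have $|\phi''(x-z)|\le\phi(x)\omega(x)$, where $\omega(x)=(2+|x|)^2e^{|x|}$. Hence

$$|\partial_v\pi_v(y)|\le e_n\,\pi_v(y)\,E[\omega(\mathcal N)\mid\mathcal N+Y_v=y].$$

Jensen's inequality gives $\int(\partial_v\pi_v)^2/\pi_v\le Ce_n^2$. Integrating over $v$, the squared Hellinger distance is at most $Ce_n^2=o(1/n)$.

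*Intermediate jumps.* These form Poisson processes of total intensity $O(\lambda)$. The ratio of their intensities is within $\zeta=|\delta|n^{o(1)}$ of $1$.

Under the unperturbed law, let $J$ be the number of these jumps, $Y$ their sum, and $\mathcal R$ the likelihood ratio of the two Poisson processes. Then $|\mathcal R-1|\le C\lambda\zeta$ if $J=0$, and $|\mathcal R-1|\le C2^J\zeta$ otherwise. So the two densities $\pi_0,\pi_1$ of $\mathcal N+Y$ satisfy

$$\|\pi_1-\pi_0\|_\infty\le E|\mathcal R-1|\le C\lambda\zeta,\qquad\pi_0\ge\phi/2.$$

Choose $\gamma'\in(\gamma,1)$ and put $y_0=\gamma'\sqrt{(2-\alpha)L}$. Since $e^{y_0^2/2}=\lambda^{-\gamma'^2}$,

$$\int_{|y|\le y_0}\frac{(\pi_1-\pi_0)^2}{\pi_0}\le n^{o(1)}\lambda^{2-\gamma'^2}\zeta^2=o(1/n).$$

For the remaining region, use conditional Jensen and separate the cases $J=0$, $J=1$ and $J\ge2$:

$$\int_{|y|>y_0}\frac{(\pi_1-\pi_0)^2}{\pi_0}\le E\big[(\mathcal R-1)^2;\,|\mathcal N+Y|>y_0\big]\le C\zeta^2\Big(\lambda^2+\lambda P\big(|\mathcal N|>\tfrac{\gamma'-\gamma}2\sqrt{(2-\alpha)L}\big)\Big).$$

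The last probability is $O(n^{-\eta})$, so this is also $o(1/n)$. The $\chi^2$ divergence dominates the squared Hellinger distance, which proves the lemma. ∎

By Lemma 5 we may compute all risks under $\tilde P_{n,\vartheta}$. For the lower bound we may also reveal the whole path to the statistician.

Under $\tilde P_{n,0}$, the values $|\Delta X_t|/\tau_t$ exceeding $\gamma$ form a Poisson process $\mathcal P$ with intensity exactly $N\Lambda\nu_\alpha$ on $(\gamma,\infty)$. Put $\psi_0(z)=\log z-1/\alpha$. Then

$$\log\frac{d\tilde P_{n,\vartheta}}{d\tilde P_{n,0}}=-\delta\int\psi_0\,d\mathcal P-N\Lambda\int_\gamma^\infty(e^{-\delta\psi_0}-1)\,d\nu_\alpha=-\vartheta S_n^\gamma-\tfrac12\vartheta^2I_\gamma+o(1),$$

where

$$S_n^\gamma=N^{-1/2}\int_\gamma^\infty\psi_0\,d(\mathcal P-N\Lambda\nu_\alpha),\qquad I_\gamma=\Lambda\int_\gamma^\infty\psi_0^2\,d\nu_\alpha.$$

The variable $S_n^\gamma$ is asymptotically centered normal with variance $I_\gamma$. These experiments are therefore locally asymptotically normal.

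Since $\sqrt N(\alpha_\vartheta-\alpha)=\vartheta$, the Hájek–Le Cam minimax theorem [15, §3.11] gives the lower bound $E\mathcal L(I_\gamma^{-1/2}\mathcal N_1)$. As $\gamma\uparrow1$, $I_\gamma\to\Lambda/\alpha^2$. This proves the inequality.

For attainment, note that $(S_n,S_n^\gamma)$ is asymptotically jointly normal with covariance $\Lambda/\alpha^2$. By (1) and Le Cam's third lemma, if $\vartheta_n\to\vartheta$ then under $\tilde P_{n,\vartheta_n}$,

$$\sqrt N(\hat\alpha-\alpha)\Rightarrow\vartheta+\alpha\Lambda^{-1/2}\mathcal N_1.$$

Lemma 5 transfers this to $P_{n,\vartheta_n}$. A subsequence argument gives convergence of the risk, uniformly over $|\vartheta|\le B$.

Finally, $\log x_t\sim-L/2$ uniformly in $t$. So, uniformly for bounded $\vartheta$,

$$\frac{2\sqrt N}{LA^\pm}(A_\vartheta^\pm-A^\pm)=-\vartheta+o(1).$$

Since $\mathcal L$ is uniformly continuous, the same lower bound holds for $A^\pm$. It is attained by $\hat A^\pm$, by (3) and contiguity. ∎
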